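# Hyperbolic manifolds dominate all manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjecture of Kotschick and Löh that every closed oriented manifold of dimension $n\ge2$ is dominated by a closed real hyperbolic manifold. The dominating manifold can be chosen among the finite covers of one fixed manifold, and the degree can be chosen to depend only on $n$. We also determine which integral homology classes are represented by closed hyperbolic manifolds: exactly those represented by smooth manifolds with vanishing rational Pontryagin classes. In particular, degree one can always be achieved if and only if $n\le5$.

## 1. Introduction

Throughout, $n\ge2$, and manifolds are connected and oriented unless stated otherwise. A *hyperbolic manifold* has constant curvature $-1$. A closed manifold $M$ *dominates* $N$ if there is a map $M\to N$ of nonzero degree. It *represents* $\alpha\in H_n(Y;\mathbb Z)$ if $f_*[M]=\alpha$ for some map $f\colon M\to Y$. Here $Y$ is any path-connected space; by CW approximation we may take it to be a CW complex.

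Boileau, Boyer and Wang [BBW] used roots of torsion polynomials to limit what a single 3-manifold can dominate. Liu [Li] later settled the finiteness problem behind their paper. The complementary question, due to Carlson and Toledo [CT], asks for a natural class of manifolds that together dominate everything. Kotschick and Löh proposed an answer.

**Conjecture** [KL, Conjecture 7.2]. *Every closed $n$-manifold is dominated by a closed hyperbolic $n$-manifold.*

### Previous results

- The case $n=2$ is elementary, and the case $n=3$ is due to Brooks [Br].
- Sun [Su] showed that the finite covers of any closed hyperbolic 3-manifold dominate all closed 3-manifolds. Liu and Sun [LS] achieved degree one.
- Gaifullin [Ga] proved the case $n=4$. His proof uses compact right-angled hyperbolic polytopes, which do not exist for $n\ge5$.
- In all dimensions, Ontaneda [On], building on Charney and Davis [CD], obtained domination by manifolds with curvature in $[-1-\varepsilon,-1]$.
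- Bustamante, Reyes and Riolo [BRR] recently obtained constant curvature for certain flat targets.

To my knowledge, the conjecture was open for every $n\ge5$.

### New results

A group is *cubulated* if it acts properly and cocompactly on a CAT(0) cube complex. Let $d_n$ be the product of the exponents of the stable homotopy groups of spheres $\pi_1^s,\dots,\pi_{n-1}^s$. These groups are finite by Serre's theorem.

**Theorem A.** *Let $M$ be a closed aspherical $n$-manifold whose fundamental group is word-hyperbolic and cubulated.*

1. *Every closed stably parallelizable $n$-manifold receives a degree-one map from a finite cover of $M$.*
2. *For every $Y$ and every $\alpha\in H_n(Y;\mathbb Z)$, the class $d_n\alpha$ is represented by a finite cover of $M$.*

The hypothesis holds for closed arithmetic hyperbolic manifolds of simple type [BW], which exist in every dimension. So **the Kotschick–Löh conjecture is true**. The hypothesis also holds for all closed hyperbolic 3-manifolds [KM, BW], where (1) is the theorem of Liu and Sun, and for the strict hyperbolizations treated in [LR].

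Part (1) is sharp. Every closed hyperbolic manifold has a stably parallelizable finite cover [Sul]. If $M$ is stably parallelizable, then (1) says that its finite covers represent exactly the classes coming from framed bordism.

Allowing the hyperbolic manifold to vary, we solve Steenrod's realization problem for hyperbolic manifolds.

**Theorem B.** *For $\alpha\in H_n(Y;\mathbb Z)$ the following are equivalent.*

1. *$\alpha$ is represented by a closed hyperbolic manifold.*
2. *$\alpha$ is represented by a closed smooth manifold whose rational Pontryagin classes vanish.*
3. *$\alpha=f_*[N]$ for a closed smooth manifold $N$ and a map $f\colon N\to Y$ such that $\langle p_I(N)\cup f^*y,[N]\rangle=0$ for all Pontryagin monomials $p_I$ of positive degree and all $y\in H^{>0}(Y;\mathbb Q)$.*
4. *$\alpha$ is represented by a closed arithmetic hyperbolic manifold of simple type.*

**Corollary C.** *For $2\le n\le5$, every closed $n$-manifold receives a degree-one map from a closed hyperbolic manifold. For $n\ge6$, every map from a closed hyperbolic $n$-manifold to $\mathbb{CP}^3\times T^{n-6}$ has degree divisible by $3$.*

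### Method

A punctured stably parallelizable manifold $W$ immerses in $\mathbb R^n$. We construct a proper degree-one map from an infinite cover of $M$ to $\mathbb R^n$ which varies only across a very sparse system of walls (§3). Pulling back $W$ gives a compact space immersed in $M$. Sparseness forces its relevant component to embed in a finite cover, and we collapse the complement (§4). Theorem B follows from an equivariant version of this construction and a bordism computation (§5).

Several ingredients have precedents. Pulling back along a degree-one map, and keeping walls far apart, come from hyperbolization [CD, On]. Embedding a quasiconvex piece by separability and then pinching is Sun's strategy [Su]. Real moment-angle complexes were used for domination in [Ga]. The logarithm map is used as in Gromov and Lawson's work on enlargeability [GL].

## 2. The geometric statement, and separability

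We treat two settings at once.

- **(I)** $Z$ is the universal cover of a manifold $M$ as in Theorem A, $\Gamma=\pi_1M$, $G=1$, and $z_0\in Z$ is any point.
- **(II)** $Z=\mathbb H^n$, and $\Gamma$ is a cubulated cocompact lattice of orientation-preserving isometries, possibly with torsion. The subgroup $G<\Gamma$ is finite and fixes $z_0\in Z$. We regard $G$ as a subgroup of $SO(n)=SO(T_{z_0}Z)$.

**Theorem D.** *Let $W$ be a compact smooth $n$-manifold with $\partial W\ne\emptyset$. Suppose that $TW\cong\widehat W\times_G\mathbb R^n$ as oriented bundles, for some principal $G$-bundle $\widehat W\to W$ (possibly disconnected). Then there are a torsion-free finite-index subgroup $\Gamma_*<\Gamma$ and a map $Z/\Gamma_*\to W/\partial W$ carrying the fundamental class to $[W,\partial W]$.*

Let $\Gamma$ act properly and cocompactly on the CAT(0) cube complex $X$. We use the CAT(0) metric, in which triangles are $\delta$-slim for some $\delta$. Both $Z$ and $X$ are classifying spaces for proper $\Gamma$-actions. So there are equivariant maps
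$$q\colon Z\to X,\qquad p\colon X\to Z$$
with $pq$ equivariantly homotopic to the identity. By cocompactness, these maps and the homotopy are proper.

Fix a $G$-equivariant map $u\colon Z\setminus\{z_0\}\to\mathbb R^n\setminus\{0\}$ of degree one on a small sphere around $z_0$. In (II) use the inverse of the exponential map. In (I) the inclusion of the small sphere is a homotopy equivalence: for $n\ge3$ it is a homology equivalence of simply connected spaces, and for $n=2$ the space $Z$ is a plane.

By Agol [Ag] and Haglund–Wise [HW], $\Gamma$ is virtually compact special, residually finite and virtually torsion-free, and its quasiconvex subgroups are separable (closed in the profinite topology). By Minasyan [M1], a product of two quasiconvex subgroups is then separable too. Recall that finite intersections of quasiconvex subgroups are quasiconvex. So is any subgroup acting cocompactly on a nonempty quasiconvex subset of $X$.

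Bars denote closures in the profinite completion $\widehat\Gamma$. The first lemma is a form of the Wilson–Zalesskii property; compare [M2].

**Lemma 2.1.** *If finitely many left cosets of quasiconvex subgroups have empty intersection, so do their images in some finite quotient of $\Gamma$.*

*Proof.* We first show that $\overline C\cap\overline{C'}=\overline{C\cap C'}$ for two such cosets. Let $x\in\overline C\cap\overline{C'}$, and let $O\ni x$ be a coset of an open normal subgroup. Then $C\cap O=aA$ and $C'\cap O=bB$, with $A,B$ quasiconvex. Both closures contain $x$, so
$$a^{-1}b\in\overline A\,\overline B\cap\Gamma=AB.$$
Hence $C\cap C'\cap O\neq\emptyset$, which proves the equality.

By induction, the closures of the given cosets have empty intersection. The lemma follows from compactness of $\widehat\Gamma$. ∎

**Lemma 2.2.** *Let $D_1,\dots,D_l\subset X$ be closed sets, and let $A_i$ be a quasiconvex subgroup acting cocompactly on $D_i$. There is a finite-index normal subgroup $\Theta\lhd\Gamma$ such that, for all $\gamma_1,\dots,\gamma_l\in\Theta$,*
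$$\bigcap_i\gamma_iD_i\ne\emptyset\quad\Longrightarrow\quad\bigcap_i\gamma_iA_i\ne\emptyset .$$

*Proof.* Choose a compact set $K$ with $\Gamma K=X$. For each $i$, only finitely many cosets $g_iA_i$ satisfy $g_iD_i\cap K\ne\emptyset$. By Lemma 2.1, choose $\Theta$ so that every tuple $(g_iA_i)_i$ of these cosets with empty intersection still has empty intersection in $\Gamma/\Theta$.

Given $x\in\bigcap\gamma_iD_i$, choose $g$ with $gx\in K$. The cosets $g\gamma_iA_i$ belong to the finite list, and all contain $g$ modulo $\Theta$. So they intersect. ∎

The conclusion persists when $\Theta$ is made smaller. We may therefore impose it for finitely many lists at once, and the lists may have repeated entries.

**Lemma 2.3.** *A torsion-free quasiconvex subgroup $A$ lies in a torsion-free finite-index subgroup of $\Gamma$.*

*Proof.* Every finite-index subgroup of $A$ is separable in $\Gamma$, so $\overline A\cong\widehat A$. The group $A$ is virtually compact special [HW, Corollary 7.8]. It has finite cohomological dimension because it acts freely on $X$. Virtually compact special groups are cohomologically good, and a good group of finite cohomological dimension has torsion-free profinite completion [MZ, §3]. Thus $\overline A$ is torsion-free.

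The group $\Gamma$ has finitely many conjugacy classes of nontrivial torsion elements. Their $\widehat\Gamma$-conjugates form a compact set disjoint from $\overline A$, hence from $\overline AO$ for some open normal subgroup $O$. Take $\Gamma\cap\overline AO$. ∎

## 3. A sparse map to Euclidean space

Suppose a map from $Z$ to $\mathbb R^n$ has a compact set $Z_0$ as an open subset of its zero set. Its *local degree along $Z_0$* is obtained by pulling back the generator of $H^n(\mathbb R^n,\mathbb R^n\setminus0)$ to $H^n(Z,Z\setminus Z_0)$, using excision, and evaluating on the orientation class.

**Proposition 3.1.** *There are a nonempty compact connected $G$-invariant set $Q\subset X$ and a constant $k\ge0$ with the following property. For every $R\ge k+1$ there are a torsion-free subgroup $\Lambda<\Gamma$ normalized by $G$, and a $\Lambda$-invariant, $G$-equivariant Lipschitz map $F\colon X\to\mathbb R^n$, such that:*

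- **(F1)** *The induced map $X/\Lambda\to\mathbb R^n$ is proper.*
- **(F2)** *$F^{-1}(0)$ is the disjoint union of the sets $\gamma Q$, $\gamma\in\Lambda$, and $Fq$ has local degree one along $q^{-1}(Q)$.*
- **(F3)** *If $d(x,y)\le R$, every point of $[x,y]$ is within distance $k$ of a point at which $F$ takes the value $F(x)$ or $F(y)$.*

It is essential that $k$ does not depend on $R$. The proof takes five steps.

### Step 1. A finite system of walls

Choose a nonempty compact convex $G$-invariant subcomplex $Q\supset p^{-1}(z_0)$. Let $H_1,\dots,H_m$ be the hyperplanes dual to edges with exactly one endpoint in $Q$. They do not meet $Q$. Let $N_j\cong H_j\times[0,1]$ be the closed carrier of $H_j$.

Define $h_j\colon X\to[0,1]$ to be the interval coordinate on $N_j$, extended by $0$ on the side containing $Q$ and by $1$ on the other side. Preimages of intervals under $h_j$ are convex. Put
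$$O_j=\{0<h_j<1\},\qquad h=(h_1,\dots,h_m).$$
Every vertex outside $Q$ is separated from $Q$ by some $H_j$, so $h^{-1}(0)=Q$. The group $G$ permutes the indices, and $h$ is equivariant.

The map $h$ sends each cube onto a face of $[0,1]^m$. Hence there is a compact set $Q^+\supset Q$ with $h(Q^+)=h(X)$. Set
$$k=2\delta+\operatorname{diam}Q^+ .$$

Let $L$ be the flag complex on $\{1,\dots,m\}$ in which $i$ and $j$ are adjacent when $H_i$ crosses $H_j$. Let $cL\subset[0,\infty)^m$ be the cone of vectors whose support is empty or a simplex of $L$. We identify $L$ with the slice $\sum t_j=1$ of this cone.

If $i\neq j$ and $h_i,h_j$ are both positive at some point, then $(h_i,h_j)$ takes the value $(1,1)$ at some vertex. It takes the values $(0,0)$, $(1,0)$, $(0,1)$ at vertices in or adjacent to $Q$. So $H_i$ crosses $H_j$. It follows that $h(X)\subset cL$.

### Step 2. A map from the cone

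*Claim. There is a $G$-equivariant, positively homogeneous, piecewise linear map $\lambda\colon cL\to\mathbb R^n$ with $\lambda^{-1}(0)=\{0\}$, such that $\lambda hq$ has local degree one along $Z_0=q^{-1}(Q)$.*

Pairwise crossing hyperplanes meet in a cube. So for each simplex $\tau$ of $L$, the closed convex set $X_\tau=\bigcap_{j\in\tau}\{h_j=1\}$ is nonempty. Fix a $G$-fixed point of $X$, and send the barycenter of $\tau$ to the point of $X_\tau$ nearest to it. Extend over each barycentric simplex $\tau_0\subset\dots\subset\tau_i$ by geodesic coning, in this order. The image of that simplex lies in $X_{\tau_0}$. We obtain an equivariant map $\beta\colon L\to X\setminus Q$.

For $x\notin Q$, let $\bar h(x)=h(x)/\sum_jh_j(x)\in L$. The points $x$ and $\beta\bar h(x)$ lie in a common convex set $\{h_j>0\}$. Hence the geodesic homotopy from the identity to $\beta\bar h$ stays in $X\setminus Q$.

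Replace $up\beta\colon L\to\mathbb R^n\setminus0$ by its linear interpolation on a sufficiently fine iterated barycentric subdivision. This preserves equivariance and the homotopy class in $\mathbb R^n\setminus0$. Let $\lambda$ be the homogeneous extension. Then
$$\lambda hq\simeq upq\colon\ Z\setminus Z_0\longrightarrow\mathbb R^n\setminus0 .$$

The generator of $H^n(\mathbb R^n,\mathbb R^n\setminus0)$ is the coboundary of the generator of $H^{n-1}(\mathbb R^n\setminus0)$. By naturality, its pullback under $\lambda hq$ equals the pullback of the orientation generator under
$$pq\colon(Z,Z\setminus Z_0)\to(Z,Z\setminus\{z_0\}).$$
Since $pq$ is properly homotopic to the identity, the claim follows.

### Step 3. Sparse translates

Now fix $R\ge k+1$. Let $S_j<\Gamma$ be the stabilizer of the function $h_j$. It acts cocompactly on $N_j$, so it is quasiconvex. Choose a torsion-free finite-index normal subgroup $\Gamma_0\lhd\Gamma$ such that $\gamma Q\cap Q=\emptyset$ for $1\ne\gamma\in\Gamma_0$, and such that the following holds.

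> **(S)** For every closed ball $B$ of radius $2R$ there is $g\in\Gamma$ such that, for all $j$ and all $\gamma\in\Gamma_0$, if $\gamma N_j$ meets $B$ then $\gamma S_j=gS_j$.

To obtain (S), apply Lemma 2.2 to the closed $2R$-neighborhoods of the $N_j$. Applied to two copies of the $j$th neighborhood, it shows that at most one coset $\gamma S_j$ occurs for each $j$. Applied to each subset of the indices, it shows that the cosets which occur have a common element $g$.

Property (S) has three consequences.

- (a) If $\gamma\in\Gamma_0$ and $\gamma N_j\cap N_j\ne\emptyset$, then $\gamma\in S_j$.
- (b) If $i\ne j$ and $\Gamma_0O_i\cap\Gamma_0O_j\ne\emptyset$, then $O_i\cap O_j\neq\emptyset$, so $H_i$ crosses $H_j$.
- (c) A ball $B_0$ of radius $2R$ centered in $Q$ contains a neighborhood of $Q$ and meets each $N_j$. It therefore meets no other $\Gamma_0$-translate of $N_j$.

### Step 4. Isolating $Q$

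Let $U_j$ be the component of $X\setminus\Gamma_0O_j$ containing $Q$. It is an intersection of combinatorial half-spaces, hence a convex subcomplex. Its stabilizer $A_j$ in $\Gamma_0$ acts cocompactly on it, so $A_j$ is quasiconvex. Since $Q\subset U_j\subset\{h_j=0\}$, we have $\bigcap_jU_j=Q$.

Choose a finite-index normal subgroup $\Gamma_1\lhd\Gamma$ inside $\Gamma_0$ that satisfies Lemma 2.2 for the list $(U_j,A_j)_{j=1}^m$. Require the same, for each $j$, for two copies of the closed $1$-neighborhood of $U_j$. Put
$$\Gamma'=\bigcap_j\Gamma_1A_j .$$
This is a finite-index subgroup of $\Gamma_0$ normalized by $G$. We claim that
$$\bigcap_j\Gamma_1U_j=\Gamma'Q. \tag{3.1}$$
The inclusion $\supset$ is clear. Conversely, let $x\in\bigcap\gamma_jU_j$ with $\gamma_j\in\Gamma_1$. There is $\gamma\in\bigcap\gamma_jA_j\subset\Gamma'$, and then $x\in\bigcap\gamma U_j=\gamma Q$.

On $X\setminus\Gamma_0O_j$, define $s_j$ to be $0$ on $\Gamma_1U_j$ and $1$ on all other components. By (a), we can extend $s_j$ by linear interpolation across the disjoint carriers $\gamma N_j$.

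The side $N_j\cap\{h_j=0\}$ of the carrier lies in $U_j$. The other side is disjoint from $U_j$ and within distance one of it. By the choice of $\Gamma_1$, it is disjoint from $\Gamma_1U_j$. Thus $s_j=h_j$ on $N_j$, and hence on $B_0$ by (c).

The map $s=(s_1,\dots,s_m)$ is Lipschitz, $\Gamma'$-invariant and $G$-equivariant. It equals $h$ near $Q$, and $s^{-1}(0)=\Gamma'Q$ by (3.1). By (b), it takes values in the real moment-angle complex
$$\mathcal R=\bigl\{t\in[0,1]^m:\ \{j:0<t_j<1\}\text{ is empty or a simplex of }L\bigr\}.$$

### Step 5. The map $F$

Every vertex link of $\mathcal R$ is the flag complex $L$. So the universal cover $\Sigma$ of $\mathcal R$ is a locally finite CAT(0) cube complex. Choose $o\in\Sigma$ above $0$, and lift the $G$-action so that it fixes $o$. Lift $s$ to $\tilde s\colon X\to\Sigma$ with $\tilde s(Q)=o$.

By uniqueness of lifts, $\tilde s$ is $G$-equivariant. It is also equivariant for a homomorphism from $\Gamma'$ to the deck group of $\Sigma$, with kernel
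$$\Lambda=\{\gamma\in\Gamma':\tilde s\circ\gamma=\tilde s\}.$$
The subgroup $\Lambda$ is normalized by $G$. Since the deck group acts freely, $\tilde s^{-1}(o)=\Lambda Q$. Since the deck group acts properly and $\Gamma'$ acts cocompactly on $X$, the map $X/\Lambda\to\Sigma$ is proper.

The tangent cone of $\Sigma$ at $o$ is $cL$ with its path metric. Let $\log\colon\Sigma\to cL$ send $y$ to the vector of length $d(o,y)$ pointing along $[o,y]$. This map is proper and $G$-equivariant. It is $1$-Lipschitz by the CAT(0) law of cosines [BH, II.1]. Near $o$ it agrees with the covering projection. Define
$$F=\lambda\circ\log\circ\,\tilde s .$$
Then (F1) holds and $F^{-1}(0)=\Lambda Q$. Near $Q$ we have $F=\lambda h$, so Step 2 gives (F2).

For (F3), let $B$ be the closed ball of radius $2R$ about $x$, and take $g$ as in (S). For each $j$, either no $\Gamma_0$-translate of $N_j$ meets $B$, or $gN_j$ is the only one. In both cases $s_j$ is constant on each convex set $B\cap g\,h^{-1}(t)$. These sets are connected, so $\tilde s$ and $F$ are constant on them too.

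Choose $x',y'\in gQ^+$ in the same fibers of $h\circ g^{-1}$ as $x,y$ respectively. Any point of $[x,y]$ is within $2\delta$ of $[x,x']\cup[x',y']\cup[y',y]$. It is therefore within $k$ of a point $v\in[x,x']\cup[y,y']$. We have $v\in B$, because $R+k\le2R$. The fibers of $h\circ g^{-1}$ are convex, so $F(v)\in\{F(x),F(y)\}$. This proves Proposition 3.1. ∎

## 4. Proof of Theorem D

### Step 1. An equivariant immersion

We use the Gromov–Phillips theorem [Gr, Ph]. It says that a bundle epimorphism from the tangent bundle of an open manifold to the normal bundle of a foliation is homotopic, through such epimorphisms, to one induced by a map transverse to the foliation.

Attach an open collar to $W$, and let $V\supset\widehat W$ be the corresponding $G$-cover. Foliate $V\times_G\mathbb R^n$ by the images of the sets $V\times\{t\}$. Apply the theorem to the zero section $V/G\to V\times_G\mathbb R^n$, covered by the given bundle isomorphism. The resulting transverse map is homotopic to the zero section, so it lifts to an equivariant map $V\to V\times\mathbb R^n$. Its second coordinate is an orientation-preserving, $G$-equivariant local diffeomorphism
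$$\iota\colon V\to\mathbb R^n .$$

We may assume that $\iota(w_0)=0$ for an interior point $w_0$ of $\widehat W$. To arrange this, take $w\in\partial\widehat W$ and an immersed arc in $\mathbb R^n$ that leaves $\iota(w)$ in the outward direction and passes through $0$. Attach to $\widehat W$ at $w$ a thin finger immersed along this arc, and attach its translates at the points $gw$, $g\in G$. This does not change the equivariant diffeomorphism type of $\widehat W$. Redefine $V$ by adding a thin collar.

By compactness there is $\eta>0$ such that every $w\in\widehat W$ has an open neighborhood $V_w\subset V$ with two properties:

- $\iota$ maps $V_w$ homeomorphically onto the open $\eta$-ball about $\iota(w)$;
- $gw\notin V_w$ for $1\ne g\in G$.

If $w'\in V_w\cap\widehat W$, the local inverses of $\iota$ at $w$ and $w'$ agree at $\iota(w')$. They therefore agree on the intersection of the two balls, which is connected.

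### Step 2. Constants

Take $k$ from Proposition 3.1 and put $r=2k+1$. The local-to-global principle for quasigeodesics and the Morse lemma [CDP, Chapter 3] give a constant $c=c(\delta,r)\ge1$ with the following property.

> **(LG)** Suppose $x_0,\dots,x_l\in X$ satisfy $|i-j|-1\le d(x_i,x_j)\le r|i-j|$ whenever $|i-j|\le c$. Then $l\le c\,d(x_0,x_l)+c$, and $[x_0,x_l]$ lies in the $c$-neighborhood of $\{x_0,\dots,x_l\}$.

Put
$$b=2c+4\delta+2,\qquad R=rc(b+1).$$
Take $\Lambda$ and $F$ from Proposition 3.1 for this $R$. Multiplying $F$ by a small positive constant preserves (F1)–(F3). Since $F$ is Lipschitz, we may thus assume that
$$d(x,y)\le2R\quad\Longrightarrow\quad|F(x)-F(y)|<\eta .$$

### Step 3. The pullback

Define
$$E=\{(x,w)\in X\times\widehat W:F(x)=\iota(w)\},$$
and let $\pi\colon E\to X$ be the projection. The group $\Delta=\Lambda\rtimes G<\Gamma$ acts on $E$, acting on $\widehat W$ through $G$. By (F1) the action is cocompact.

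For $e=(x,w)\in E$ and $d(x,y)\le2R$, put
$$\sigma_e(y)=\bigl(y,\ (\iota|V_w)^{-1}F(y)\bigr)\in X\times V .$$
If $e'=\sigma_e(y)$ lies in $E$, then $\sigma_e$ and $\sigma_{e'}$ agree on their common domain.

Call $e,e'\in E$ *adjacent* if $d(\pi e,\pi e')\le r$ and $e'=\sigma_e(\pi e')$. This relation is symmetric and $\Delta$-invariant. It defines a graph with vertex set $E$, whose distance we denote by $\ell$. All points of $E$ sufficiently near $e$ are adjacent to $e$, so the components of the graph are open and closed subsets of $E$.

Let $C$ be the graph component containing the connected set $Q\times\{w_0\}$, and let $A$ be its stabilizer in $\Delta$. A compact subset of $E$ meets only finitely many graph components. Hence $A$ acts cocompactly on $C$.

**Lemma 4.1.** *The map $\pi|C$ is injective, and $A$ is quasiconvex and torsion-free.*

*Proof.* We first prove a local statement:
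$$\ell(e,e')\le R/r\quad\Longrightarrow\quad e'=\sigma_e(\pi e')\ \text{ and }\ \ell(e,e')\le d(\pi e,\pi e')+1. \tag{4.1}$$
Write $e=(x,w)$ and $e'=(y,w')$. A shortest edge path from $e$ to $e'$ projects into the $R$-ball about $x$. Induction along this path gives $e'=\sigma_e(y)$.

Subdivide $[x,y]$ into $l=\lceil d(x,y)\rceil$ segments of length at most one. By (F3), move each interior subdivision point by at most $k$ to a point where $F$ equals $F(x)$ or $F(y)$. This gives points $x=v_0,\dots,v_l=y$ in the $2R$-ball about $x$, with $d(v_i,v_{i+1})\le r$. The second coordinate of $\sigma_e(v_i)$ is $w$ or $w'$, so $\sigma_e(v_i)$ lies in $E$. These points form an edge path from $e$ to $e'$, which proves (4.1).

Since $R/r\ge c$, (4.1) shows that (LG) applies to the projection of every shortest edge path in $C$. Thus $\pi(C)$ is $c$-quasiconvex, and so $A$ is quasiconvex.

Moreover, if $e,e'\in C$ and $d(\pi e,\pi e')\le b$, then (LG) gives $\ell(e,e')\le cb+c=R/r$. By (4.1),
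$$e,e'\in C,\quad d(\pi e,\pi e')\le b\quad\Longrightarrow\quad e'=\sigma_e(\pi e'). \tag{4.2}$$
Taking $\pi e=\pi e'$ shows that $\pi|C$ is injective.

Finally, let $a\in A$ have finite order. It fixes a point $y\in X$. Choose $e=(x,w)\in C$ with $d(x,y)\le d(\pi C,y)+1$. The midpoint of $[x,ax]$ is within $c$ of $\pi C$. It is also within $\delta$ of one of the segments $[x,y]$, $[ax,y]$, which have equal length. Therefore
$$d(\pi C,y)\le c+2\delta+d(x,y)-\tfrac12d(x,ax),$$
and so $d(x,ax)\le b$.

Let $g$ be the image of $a$ in $G$. Applying (4.2) to $e$ and $ae=(ax,gw)$ gives $gw\in V_w$, so $g=1$. Thus $a$ lies in the torsion-free group $\Lambda$, and $a=1$. ∎

### Step 4. Embedding and collapsing

Let
$$\Omega=\{(z,w)\in Z\times\widehat W:(q(z),w)\in C\}.$$
By Lemma 4.1, $\Omega$ projects injectively to $Z$. Since $q$ is proper, $A$ acts cocompactly on $\Omega$. Write the image of $\Omega$ in $Z$ as $AK$ with $K$ compact.

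Only finitely many $\gamma\in\Gamma\setminus A$ satisfy $\gamma K\cap K\ne\emptyset$. By separability of $A$ and Lemma 2.3, there is a torsion-free finite-index subgroup $\Gamma_*\supset A$ containing none of them. Then the compact space $\Omega/A$ embeds in the closed manifold $M_*=Z/\Gamma_*$.

The points $[z,w]\in\Omega/A$ with $w\notin\partial\widehat W$ form an open subset of $M_*$. Indeed, for such a point put $e=(q(z),w)$; then $\sigma_e(q(z'))\in C$ for all $z'$ near $z$. We therefore get a continuous map
$$\varphi\colon M_*\to W/\partial W$$
by sending $[z,w]\in\Omega/A$ to the image of $w$, and all other points to the base point.

We compute the degree of $\varphi$ at the image $\bar w_0\in W$ of $w_0$. Suppose $(x,gw_0)\in C$ with $g\in G$. Then $F(x)=0$, so $x\in\gamma Q$ for some $\gamma\in\Lambda$. Hence
$$(x,gw_0)\in\gamma g\,(Q\times\{w_0\}).$$
The component $\gamma gC$ meets $C$, so $\gamma g\in A$. Also, distinct elements of $\Delta$ carry $Q\times\{w_0\}$ to disjoint sets.

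It follows that $\varphi^{-1}(\bar w_0)$ is a single embedded copy of $q^{-1}(Q)$. Near this copy, in the oriented chart of $W$ given by $\iota$ at $w_0$, the map $\varphi$ is $Fq$. By (F2) its degree is one. This proves Theorem D. ∎

## 5. Proofs of the main results

We use the following standard fact. A compact connected smooth $n$-manifold with nonempty boundary has the homotopy type of a complex of dimension at most $n-1$. Hence stably isomorphic oriented rank-$n$ bundles over it are isomorphic.

### Proof of Theorem A

Let $N$ be closed and stably parallelizable, and let $W$ be the complement of an open ball in $N$. Then $W$ is parallelizable and $W/\partial W\cong N$. Theorem D in setting (I) gives (1).

For (2), consider the Atiyah–Hirzebruch spectral sequence for the framed bordism of $Y$. For $2\le i\le n$, the $i$th differential leaving position $(n,0)$ takes values in a subquotient of $H_{n-i}(Y;\pi^s_{i-1})$. Later differentials vanish. So $d_n\alpha$ survives and is represented by a closed framed manifold. Taking connected sums makes this manifold connected, and (1) applies. ∎

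### Reduction to a finite structure group

Let $T<SO(n)$ be the standard maximal torus, $P$ its normalizer, and $P_0$ the group of signed permutation matrices in $P$. Then $P=TP_0$. For $a\ge1$, let
$$G_a=\{t\in T:t^a=1\}\cdot P_0 .$$
These are finite groups, directed by divisibility. Let $P_\infty$ be their union, with the discrete topology. Fix a base point $y_0\in Y$.

**Lemma 5.1.** *Suppose $\alpha$ satisfies condition (3) of Theorem B. Then for some $a$ there are a manifold $W$ as in Theorem D with $G=G_a$, and a map $(W,\partial W)\to(Y,y_0)$ carrying $[W,\partial W]$ to $\alpha$.*

*Proof.* Manifolds in this proof may be disconnected until the last paragraph. For $H=P$ or $P_\infty$, let $\xi_H$ be the standard oriented rank-$n$ bundle over $BH$. Let $MH$ be the Thom spectrum of $\mathbb R^n-\xi_H$. By the Pontryagin–Thom construction, $\pi_n(MH\wedge Y)$ is the bordism group of compact smooth $n$-manifolds $W$ equipped with

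- a map $(W,\partial W)\to(Y,y_0)$,
- a map $\kappa\colon W\to BH$, and
- a stable isomorphism $TW\cong\kappa^*\xi_H$.

*Reduction to $P$.* We use the Becker–Gottlieb transfer [BG] in geometric form. Let $f\colon N\to Y$ be as in (3). Let $\rho\colon\operatorname{Fr}(N)/P\to N$ be the quotient of the oriented orthonormal frame bundle. Its fiber has Euler characteristic
$$\chi(SO(n)/P)=\chi(SO(n)/T)/|P/T|=1.$$
Let $N'$ be the zero set of a generic section of the vertical tangent bundle $\nu$. Along $N'$ we have $TN'\oplus\nu\cong\rho^*TN\oplus\nu$. So $TN'$ is stably isomorphic to $\rho^*TN$, which has structure group $P$.

Give $N'$ the resulting orientation. The signed count of points of $N'$ in a generic fiber is the sum of the indices of a vector field on that fiber, which is one by Poincaré–Hopf. So $\rho|N'$ has degree one. Therefore $f\rho\colon N'\to Y$ represents $\alpha$, still satisfies (3), and defines a class $\zeta\in\pi_n(MP\wedge Y)$.

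*Reduction to $P_\infty$.* The map $B(\mathbb Q/\mathbb Z)\to BS^1$ is an isomorphism on homology modulo every prime, and $B(\mathbb Q/\mathbb Z)$ is rationally acyclic. The groups $P_\infty$ and $P$ have normal subgroups $T_{\rm tors}$ and $T$ with the same finite quotient. By the Serre spectral sequence, $BP_\infty\to BP$ is an isomorphism on homology modulo every prime, and $BP_\infty$ is rationally acyclic.

Let $\mathcal C$ be the cofiber of $MP_\infty\to MP$. It is bounded below, and by the Thom isomorphism its homology modulo every prime vanishes. By the Hurewicz theorem, multiplication by every prime is an equivalence of $\mathcal C$. So $\mathcal C$ is a rational spectrum, and
$$\pi_n(\mathcal C\wedge Y)\cong H_n(\mathcal C\wedge Y;\mathbb Q)\cong\bigoplus_{0<i<n}H_i(BP;\mathbb Q)\otimes H_{n-i}(Y;\mathbb Q).$$
The image of $\zeta$ in this group is detected by the characteristic numbers
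$$\langle\kappa^*x\cup(f\rho)^*y,[N']\rangle,\qquad x\in H^i(BP;\mathbb Q),\quad y\in H^{n-i}(Y;\mathbb Q),\quad 0<i<n.$$

Now $H^*(BP;\mathbb Q)=H^*(BT;\mathbb Q)^{P/T}=H^*(BSO(n);\mathbb Q)$. In degrees below $n$ this is spanned by Pontryagin monomials. So all these numbers vanish by (3), and $\zeta$ lifts to $\pi_n(MP_\infty\wedge Y)$.

*Choice of $W$.* Take a nonempty representative $W$ of the lift. After a homotopy, each component contains an interior ball mapped to $y_0$. Remove these balls. Then join the new boundary spheres by oriented 1-handles mapped to $y_0$, so that $W$ becomes connected with nonempty boundary. The bundle data extend over the handles, and the represented class is still $\alpha$. Since $\pi_1W$ is finitely generated, its image in $P_\infty$ lies in some $G_a$. Finally, $TW$ and $\kappa^*\xi_{P_\infty}$ are stably isomorphic, hence isomorphic. ∎

### Proof of Theorem B

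The implications (4)⇒(1) and (2)⇒(3) are trivial. The implication (1)⇒(2) holds because Pontryagin forms vanish in constant curvature.

Assume (3), and take $W$ and $G=G_a$ from Lemma 5.1. The matrix entries of $G$ lie in the totally real field
$$\mathbb K=\mathbb Q\bigl(\sqrt2,\cos(2\pi/a),\sin(2\pi/a)\bigr)\neq\mathbb Q .$$
By weak approximation, choose $\theta\in\mathbb K$ that is positive under the identity embedding and negative under all others. The quadratic form
$$-\theta x_0^2+x_1^2+\dots+x_n^2$$
has signature $(n,1)$ at the identity embedding and is definite at the others. In particular it is anisotropic over $\mathbb K$.

The group $G$, acting on the last $n$ coordinates, preserves this form and the lattice $\sum_{g\in G}g\,\mathcal O_{\mathbb K}^{n+1}$. Let $\Gamma$ be the stabilizer of this lattice in the identity component of the real orthogonal group of the form. Then $\Gamma$ is a cocompact arithmetic lattice of simple type, so it is cubulated [BW]. It contains $G$, which fixes the point of $\mathbb H^n$ on the $x_0$-axis and acts on the tangent space there by the given inclusion in $SO(n)$.

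We are in setting (II). Theorem D gives a map $\mathbb H^n/\Gamma_*\to W/\partial W\to Y$ representing $\alpha$. This proves (4). ∎

### Proof of Corollary C

Let $n\le5$. By Thom [Th], every integral class of dimension $n$ is represented by a closed smooth manifold $N$. It therefore suffices to verify (3) for $[N]\in H_n(N)$. For $n\le4$ the condition is vacuous.

For $n=5$ and $y\in H^1(N;\mathbb Z)$, the number $\langle p_1(N)\cup y,[N]\rangle$ is three times the signature of a hypersurface dual to $y$. So there is a loop $\gamma$ in $N$ with
$$\langle p_1(N)\cup y,[N]\rangle=3\langle y,\gamma\rangle\quad\text{for all }y.$$
Consider the composite
$$N\,\#\,\bigl(\overline{\mathbb{CP}}{}^2\times S^1\bigr)\longrightarrow N\vee S^1\xrightarrow{\ \mathrm{id}\vee\gamma\ }N .$$
It has degree one. The second summand contributes $-3\langle y,\gamma\rangle$ to the characteristic number, so the composite satisfies (3).

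Now let $n\ge6$, and let $f\colon M\to\mathbb{CP}^3\times T^{n-6}$ have degree $d$, with $M$ hyperbolic. Make $f$ transverse to $\mathbb{CP}^2\times\{\mathrm{pt}\}$. The preimage is a possibly disconnected closed 4-manifold $M_1$, which maps to $\mathbb{CP}^2$ with degree $d$. Its normal bundle is stably the pullback of the hyperplane bundle. Since $p_1(M)$ vanishes rationally,
$$3\operatorname{sign}(M_1)=\langle p_1(M_1),[M_1]\rangle=-d .$$
So $3$ divides $d$. ∎

## References

- [Ag] I. Agol, *The virtual Haken conjecture*, with an appendix by I. Agol, D. Groves and J. Manning, Doc. Math. 18 (2013).
- [BBW] M. Boileau, S. Boyer, S. Wang, *Roots of torsion polynomials and dominations*, Geom. Topol. Monogr. 14 (2008).
- [BG] J. Becker, D. Gottlieb, *The transfer map and fiber bundles*, Topology 14 (1975).
- [BH] M. Bridson, A. Haefliger, *Metric Spaces of Non-Positive Curvature*, Springer, 1999.
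- [Br] R. Brooks, *On branched coverings of 3-manifolds which fiber over the circle*, J. Reine Angew. Math. 362 (1985).
- [BRR] M. Bustamante, E. Reyes, S. Riolo, *Stably tangential strict hyperbolization*, arXiv:2604.05956.
- [BW] N. Bergeron, D. Wise, *A boundary criterion for cubulation*, Amer. J. Math. 134 (2012).
- [CD] R. Charney, M. Davis, *Strict hyperbolization*, Topology 34 (1995).
- [CDP] M. Coornaert, T. Delzant, A. Papadopoulos, *Géométrie et théorie des groupes*, Lecture Notes in Math. 1441, Springer, 1990.
- [CT] J. Carlson, D. Toledo, *Harmonic mappings of Kähler manifolds to locally symmetric spaces*, Publ. Math. IHÉS 69 (1989).
- [Ga] A. Gaifullin, *Universal realisators for homology classes*, Geom. Topol. 17 (2013).
- [GL] M. Gromov, H. B. Lawson, *Spin and scalar curvature in the presence of a fundamental group I*, Ann. of Math. 111 (1980).
- [Gr] M. Gromov, *Stable mappings of foliations into manifolds*, Izv. Akad. Nauk SSSR Ser. Mat. 33 (1969).
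- [HW] F. Haglund, D. Wise, *Special cube complexes*, Geom. Funct. Anal. 17 (2008).
- [KL] D. Kotschick, C. Löh, *Fundamental classes not representable by products*, J. London Math. Soc. 79 (2009).
- [KM] J. Kahn, V. Markovic, *Immersing almost geodesic surfaces in a closed hyperbolic three manifold*, Ann. of Math. 175 (2012).
- [Li] Y. Liu, *Finiteness of nonzero degree maps between three-manifolds*, J. Topol. 13 (2020).
- [LR] J.-F. Lafont, L. Ruffoni, *Special cubulation of strict hyperbolization*, Invent. Math. 236 (2024).
- [LS] Y. Liu, H. Sun, *Virtual 1-domination of 3-manifolds*, Compos. Math. 154 (2018).
- [M1] A. Minasyan, *Separable subsets of GFERF negatively curved groups*, J. Algebra 304 (2006).
- [M2] A. Minasyan, *On double coset separability and the Wilson–Zalesskii property*, Bull. London Math. Soc. 55 (2023).
- [MZ] A. Minasyan, P. Zalesskii, *Virtually compact special hyperbolic groups are conjugacy separable*, Comment. Math. Helv. 91 (2016).
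- [On] P. Ontaneda, *Riemannian hyperbolization*, Publ. Math. IHÉS 131 (2020).
- [Ph] A. Phillips, *Smooth maps transverse to a foliation*, Bull. Amer. Math. Soc. 76 (1970).
- [Su] H. Sun, *Virtual domination of 3-manifolds*, Geom. Topol. 19 (2015).
- [Sul] D. Sullivan, *Hyperbolic geometry and homeomorphisms*, in *Geometric Topology*, Academic Press, 1979.
- [Th] R. Thom, *Quelques propriétés globales des variétés différentiables*, Comment. Math. Helv. 28 (1954).
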